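\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\e}{\mathrm{e}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hei}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\de}{\,\mathrm{d}}

\begin{document}

\title{Lebesgue Spectrum for Time-Changes of Heisenberg Nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A30, 37A17, 37A25, 11L15, 60L90}
\keywords{Nilflows; time-changes; Lebesgue spectrum; theta sums; iterated integrals}

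\begin{abstract}
Heisenberg nilflows are parabolic flows whose ergodic sums are quadratic Weyl sums. Many of their time-changes are known to be mixing, but the known rates of mixing are too slow to determine the spectral type. We show that, for almost every Heisenberg nilflow, every real-analytic time-change is either trivial or has countable Lebesgue spectrum. An open and dense set of smooth time-changes has countable Lebesgue spectrum as well. The proof does not estimate the decay of correlations. Instead, we enhance a Weyl sum with an iterated integral. We prove that the enhanced path rarely returns near the origin, and we deduce that spectral densities converge in $L^1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Changing the speed of a Heisenberg nilflow can destroy its eigenfunctions and make it mixing \cite{AFU}. In this paper we determine the spectrum of the resulting flow, for almost every nilflow and every analytic change of speed. To our knowledge, no mixing time-change of a nilflow was previously known to have absolutely continuous spectrum.

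\subsection{Heisenberg Nilflows and Theta Sums}
Let $\Hei=\R^3$ with the group law
\[
(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ab'),
\]
and let $\Gamma=\Z^3$. For irrational $\alpha$ and real $\beta$ we consider the \textbf{nilflow}
\[
\phi_t(\Gamma g)=\Gamma g\,\big(\alpha t,\ t,\ \beta t+\tfrac{\alpha}{2}t(t-1)\big)
\]
on $\Gamma\backslash\Hei$, and we call its generator $W$. Up to a constant rescaling of time, every minimal nilflow on $\Gamma\backslash\Hei$ has this form. The flow is ergodic for the Haar measure. It is not weakly mixing, because it has a linear flow on the $2$-torus as a factor \cite{AGH}.

The torus $\{\Gamma(x,0,y)\}$ is a cross-section with return time $1$. The return map is the skew-shift
\begin{equation}\label{eq:T}
T(x,y)=(x+\alpha,\ y+x+\beta).
\end{equation}
Ergodic sums of characters under $T$ are quadratic Weyl sums, or theta sums. Their size was studied by Fiedler, Jurkat and K\"orner \cite{FJK}, and from the dynamical side by Flaminio and Forni \cite{FF}. Cellarosi and Marklof \cite{CM} proved that, with a random frequency, the rescaled partial sums converge in law to the \emph{theta process}. Cellarosi and Selk \cite{CS} showed that this process has quadratic variation $t$ but is not a semimartingale. They recovered a calculus for it by enhancing the sums with their iterated integrals, which are sums over triangles. See \cite{GMO} for recent limit laws for theta sums of higher rank.

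\subsection{Time-Changes and Their Spectrum}
For a smooth positive function $\tau$ on $\Gamma\backslash\Hei$, the \textbf{time-change} $\phi^\tau$ is the flow generated by $\tau^{-1}W$. It preserves the measure with density $\tau$. We call $\tau$ \textbf{trivial} if $\tau-\int\tau=Wu$ for some smooth $u$. In that case $\phi^\tau$ is smoothly conjugate to the nilflow run at constant speed. An ergodic flow has \textbf{countable Lebesgue spectrum} if its action on $L^2$ functions of mean zero is unitarily equivalent to countably infinitely many copies of the translation action on $L^2(\R)$.

For horocycle flows, Katok and Thouvenot \cite{KT} conjectured that smooth time-changes have countable Lebesgue spectrum. Absolute continuity was proved by Forni and Ulcigrai \cite{FU} and by Tiedra de Aldecoa \cite{Ti}. The maximal spectral type was found in \cite{FU}, and the multiplicity by Fayad, Forni and Kanigowski \cite{FFK}.

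The corresponding problem for nilflows has remained open. Avila, Forni and Ulcigrai \cite{AFU} proved that, within a dense class, every non-trivial time-change of a uniquely ergodic Heisenberg nilflow is mixing. This was extended to nilflows of higher step in \cite{Ra,AFRU}. Forni and Kanigowski \cite{FK1} obtained rates of mixing for generic time-changes. Their rates are polynomial for nilflows of bounded type and stretched polynomial for almost every nilflow. For bounded type they also proved results on multiple mixing and disjointness \cite{FK2}. These rates are not known to be square-integrable, so they do not decide whether the spectrum is singular or absolutely continuous.

There is a structural reason for the difficulty. A time-changed horocycle flow shears transverse arcs by an amount of order $t$. A time-changed nilflow shears arcs in the central direction by a theta sum, which has order $\sqrt t$ and vanishes at many points. Even if we ignore the zeros, one integration by parts along such arcs gives correlations of order $t^{-1/2}$, and this is not in $L^2$.

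\subsection{Main Result}
Let $q_0=1,q_1,q_2,\ldots$ be the denominators of the convergents of $\alpha$. We assume that there is $\Lambda\ge1$ such that
\begin{equation}\label{eq:D}
\log(q_j/q_{j'})\le\Lambda(j-j')+o(j)\qquad\text{as }j\to\infty,\text{ uniformly in }0\le j'\le j.
\end{equation}
This holds whenever $j^{-1}\log q_j$ has a finite limit, hence for almost every $\alpha$ by the Khinchin--L\'evy theorem. It also holds for every $\alpha$ of bounded type.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\alpha$ satisfy \eqref{eq:D} and let $\beta\in\R$.
\begin{itemize}
\item[(i)] If $\tau>0$ is real-analytic, then either $\tau$ is trivial or $\phi^\tau$ has countable Lebesgue spectrum.
\item[(ii)] Among the positive functions in $C^\infty(\Gamma\backslash\Hei)$ there is an open and dense set, containing all non-trivial real-analytic ones, for which $\phi^\tau$ has countable Lebesgue spectrum.
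\end{itemize}
\end{theorem}

We do not treat every non-trivial smooth $\tau$; see Remark \ref{rem:smooth}.

Our approach resembles that of \cite{CS} in that we study a theta sum together with an iterated integral, and use both the H\"older bounds of the pair and the quadratic variation of the sum. In our problem the pair is the gradient of the phase in the correlation integral. The theta sum alone is a rough real-valued path and cannot be kept away from zero. We show that the enhanced path does stay away from the origin during a whole dyadic range of times, outside a set of initial points of polynomially small measure. The theorems of \cite{CS} concern random $\alpha$, so we prove the estimates we need for fixed $\alpha$ directly. The only non-classical result we quote is Theorem \ref{thm:FJK} below.

\section{The Special Flow and Its Theta Sums}
We fix $\alpha$ satisfying \eqref{eq:D}. We write $\e(z)=e^{2\pi iz}$, $e_{l,k}(x,y)=\e(lx+ky)$, and $\|z\|$ for the distance from $z\in\R$ to $\Z$. For a function denoted $\Phi$, $\Psi$, $\Xi$ or $e_{l,k}$, a further subscript $n$ indicates the ergodic sum:
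\[
\Phi_n=\sum_{0\le m<n}\Phi\circ T^m,\qquad \Phi_{-n}=-\Phi_n\circ T^{-n}\qquad(n\ge0).
\]
We use the standard facts
\begin{equation}\label{eq:cf}
q_{j+2}\ge2q_j,\qquad \|n\alpha\|>\frac1{2q_j}\quad\text{for }0<|n|<q_j.
\end{equation}
Together with \eqref{eq:D} they give
\begin{equation}\label{eq:roth}
q_{j+1}=q_j^{1+o(1)},\qquad\|n\alpha\|\ge|n|^{-1-o(1)}.
\end{equation}

\subsection{Reduction to a special flow}
The return time of $\phi^\tau$ to the cross-section is
\begin{equation}\label{eq:roof}
\Phi(x,y)=\int_0^1\tau\big(\phi_t(\Gamma(x,0,y))\big)\de t.
\end{equation}
Hence $\phi^\tau$ is isomorphic to the special flow over $T$ with roof $\Phi$. This is the flow $(p,z)\mapsto(p,z+t)$ on $\{(p,z):p\in\T^2,\ 0\le z<\Phi(p)\}$, with $(p,\Phi(p))$ identified with $(Tp,0)$. It is ergodic for $\mathrm dp\de z$, because $T$ is ergodic.

We record three properties of the map $\tau\mapsto\Phi$. It preserves analyticity. It is linear and continuous on $C^\infty$, and it has a continuous right inverse, obtained by multiplying $\Phi$ by a bump function of $t\in(0,1)$ with integral $1$. Finally, if $\Phi=\int\Phi+\gamma\circ T-\gamma$ with $\gamma$ smooth, then $\tau$ is trivial. Indeed, the formula
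\[
u(\phi_tp)=\gamma(p)+\int_0^t\Big(\tau(\phi_{t'}p)-{\textstyle\int}\Phi\Big)\de t',
\]
for $p$ in the cross-section, defines a smooth function on $\Gamma\backslash\Hei$.

\subsection{A normal form for the roof}
From \eqref{eq:T} we have
\begin{equation}\label{eq:char}
e_{l,k}\circ T^m=\e\Big(lm\alpha+km\beta+k\alpha\tfrac{m(m-1)}2\Big)\,e_{l+mk,\,k}.
\end{equation}
Let $\mathcal I=\{(l,k)\in\Z^2:k\ne0,\ 0\le l/k<1\}$. Let $\cA$ be the space of real functions $\Xi$ on $\T^2$ whose Fourier coefficients are supported in $\mathcal I$ and satisfy
\[
\|\Xi\|_{\cA}=\sum_{(l,k)\in\mathcal I}|k|^{1/2}\,|\widehat\Xi(l,k)|<\infty.
\]
By \eqref{eq:char}, the functions $e_{l,k}\circ T^m$ with $(l,k)\in\mathcal I$ and $m\in\Z$ are orthonormal. Therefore
\begin{equation}\label{eq:L2}
\|\Xi_n\|_2^2=n\|\Xi\|_2^2\qquad(\Xi\in\cA,\ n\ge0).
\end{equation}
The next lemma is the usual solution of the cohomological equation for the skew-shift; compare \cite{AFU}.

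\begin{lemma}\label{lem:normal}
Every real $\Phi\in C^\infty(\T^2)$ can be written as
\begin{equation}\label{eq:normal}
\Phi={\textstyle\int}\Phi+\Psi+\gamma\circ T-\gamma,
\end{equation}
with $\Psi\in\cA$ and $\gamma$ real and smooth. The map $\Phi\mapsto\Psi$ is linear and continuous on $C^\infty(\T^2)$, and it fixes the smooth elements of $\cA$. If $\Phi$ is real-analytic, then $|\widehat\Psi(l,k)|$ decays exponentially in $|k|$.
\end{lemma}
\begin{proof}
Each $(l',k)$ with $k\ne0$ equals $(l+mk,k)$ for a unique $(l,k)\in\mathcal I$ and $m\in\Z$. By \eqref{eq:char}, $e_{l',k}$ is a unimodular multiple of
\[
e_{l,k}\circ T^m=e_{l,k}+(e_{l,k})_m\circ T-(e_{l,k})_m .
\]
For $l\neq0$, the character $e_{l,0}$ is the coboundary of $e_{l,0}/(\e(l\alpha)-1)$. In both cases every $C^r$ norm of the transfer function grows at most polynomially in the frequency; in the second case we use \eqref{eq:roth}. Summing over the Fourier series of $\Phi$ gives \eqref{eq:normal} with
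\[
|\widehat\Psi(l,k)|\le\sum_{m\in\Z}|\widehat\Phi(l+mk,k)|.
\]
The construction commutes with complex conjugation, and the remaining claims follow.
\end{proof}

We call $\Psi$ the \textbf{normal form} of $\Phi$. If $\Psi=0$, then $\tau$ is trivial.

\subsection{Upper bounds}
We need Weyl's inequality without a logarithmic factor.

\begin{theorem}[\cite{FJK}, Theorem 6]\label{thm:FJK}
Let $a$ and $q\ge1$ be coprime integers with $|\vartheta-a/q|\le q^{-2}$. Then, for all $\xi\in\R$ and $n\ge1$,
\[
\Big|\sum_{0\le m<n}\e(\vartheta m^2+\xi m)\Big|\ll \frac n{\sqrt q}+\sqrt q,
\]
with an absolute implied constant.
\end{theorem}

\begin{lemma}\label{lem:weyl}
There is an absolute constant $C_0$ such that, for $0\le n\le q_j$, $k\neq0$, $l\in\Z$ and $\Xi\in\cA$,
\[
\|(e_{l,k})_n\|_\infty\le C_0\sqrt{|k|q_j},\qquad\|\Xi_n\|_\infty\le C_0\|\Xi\|_{\cA}\sqrt{q_j}.
\]
\end{lemma}
\begin{proof}
By Dirichlet's theorem there are coprime $a,q$ with $1\le q\le4q_j$ and $|qk\alpha/2-a|\le1/(4q_j)$. Then $\|qk\alpha\|\le1/(2q_j)$, so $q|k|\ge q_j$ by \eqref{eq:cf}. In view of \eqref{eq:char}, Theorem \ref{thm:FJK} with $\vartheta=k\alpha/2$ gives the first bound. The second follows by summation.
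\end{proof}

In particular, if $\int\Phi=1$, then \eqref{eq:normal} and \eqref{eq:roth} give
\begin{equation}\label{eq:Phin}
\Phi_n=n+O(|n|^{2/3})\qquad(n\in\Z).
\end{equation}

\section{Background on Spectral Measures}\label{sec:spectral}
Let $U_t$ be the unitary group of the special flow. For square-integrable $\mathbf f,\mathbf g$ there is a complex measure $\sigma_{\mathbf f,\mathbf g}$ on $\R$, of total variation at most $\|\mathbf f\|_2\|\mathbf g\|_2$, with
\[
\langle U_t\mathbf f,\mathbf g\rangle=\int e^{i\lambda t}\de\sigma_{\mathbf f,\mathbf g}(\lambda).
\]
We use two consequences of the spectral theorem.
\begin{itemize}
\item[(a)] The vectors $\mathbf f$ for which $\sigma_{\mathbf f,\mathbf f}$ is absolutely continuous on $\R\smallsetminus\{0\}$ form a closed invariant subspace.
\item[(b)] If the spectrum on the mean zero functions is absolutely continuous, then this space is a direct integral $\int^\oplus\mathcal H_\lambda\de\lambda$. For any $\mathbf f_1,\ldots,\mathbf f_J$ and almost every $\lambda$, the matrix of the densities of $\sigma_{\mathbf f_a,\mathbf f_b}$ is a Gram matrix of $J$ vectors of $\mathcal H_\lambda$. The spectrum is countable Lebesgue if $\dim\mathcal H_\lambda=\infty$ almost everywhere.
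\end{itemize}

Fix a real $\chi\in C_c^\infty(0,\min\Phi)$ with $\|\chi\|_2=1$, and put $\rho(t)=\int\chi(z+t)\chi(z)\de z$. To $f\in L^2(\T^2)$ we associate $\mathbf f(p,z)=f(p)\chi(z)$, and we write $\sigma_{f,g}$ for $\sigma_{\mathbf f,\mathbf g}$. From the definition of the special flow,
\begin{equation}\label{eq:corr}
C_{f,g}(t):=\langle U_t\mathbf f,\mathbf g\rangle=\sum_{n\in\Z}\int_{\T^2}f(T^np)\,\overline{g(p)}\,\rho\big(t-\Phi_n(p)\big)\de p.
\end{equation}

Let $\omega_0$ be smooth, real and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\omega(t)=(\omega_0(t/2)-\omega_0(t))\mathbf 1_{t>0}$, which is smooth and supported in $[1,4]$. Define
\begin{align*}
\mathsf s^N_{f,g}(\lambda)&=\frac1{2\pi}\int e^{-i\lambda t}\,\omega_0(t/N)\,C_{f,g}(t)\de t,\\
\Delta^N_{f,g}(\lambda)&=\frac1{2\pi}\int e^{-i\lambda t}\,\omega(t/N)\,C_{f,g}(t)\de t.
\end{align*}

\begin{lemma}\label{lem:LP}
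As $N\to\infty$, the measures $\mathsf s^N_{f,g}\de\lambda$ converge weakly to $\sigma_{f,g}$. Moreover,
\begin{equation}\label{eq:tele}
\mathsf s^{2N}_{f,g}-\mathsf s^N_{f,g}=\Delta^N_{f,g}+\overline{\Delta^N_{g,f}},
\end{equation}
and, uniformly in $N$,
\begin{equation}\label{eq:L1}
\|\Delta^N_{f,g}\|_{L^1(\R)}\ll\|f\|_2\|g\|_2.
\end{equation}
\end{lemma}
\begin{proof}
Both functions are convolutions of $\sigma_{f,g}$ with a kernel $NK(N\lambda)$, where $K$ is a fixed Schwartz function. For $\mathsf s^N_{f,g}$ we have $\int K=1$. This gives the convergence and \eqref{eq:L1}. The identity \eqref{eq:tele} follows from $C_{f,g}(-t)=\overline{C_{g,f}(t)}$.
\end{proof}

\section{Quadratic Variation and Occupation Times}\label{sec:occ}
In this section we show that the path $m\mapsto\Xi_m(p)$ spends little time near any given level. The estimate holds for every starting point $p$.

\subsection{Quadratic variation along every orbit}
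Our first lemma is a deterministic counterpart of the computation of the quadratic variation in \cite{CS}.

\begin{lemma}\label{lem:QV}
Let $\Xi\in\cA$ be a non-zero trigonometric polynomial. There is an integer $d\geq1$ such that, for all $j\ge0$ and all $p\in\T^2$,
\[
\frac1{q_{j+d}}\sum_{0\le m<q_{j+d}}\Xi_{q_j}(T^mp)^2\ge\frac12\,q_j\|\Xi\|_2^2.
\]
\end{lemma}
\begin{proof}
Suppose that the frequencies of $\Xi$ satisfy $|k|\le K$. Implied constants may depend on $\Xi$. The function $P=\Xi_{q_j}^2/q_j$ has mean $\|\Xi\|_2^2$ by \eqref{eq:L2}, and $\|P\|_2\ll1$ by Lemma \ref{lem:weyl}. Its frequencies satisfy $|k|\le2K$ and $|l|\le2Kq_j$. We average its Fourier series over $q_{j+d}$ points of the orbit.

There are $O(q_j)$ frequencies, so $\sum|\widehat P(l,k)|\ll\sqrt{q_j}$. By Lemma \ref{lem:weyl}, the terms with $k\ne0$ contribute $O(\sqrt{q_j/q_{j+d}})$.

For the terms with $k=0$, choose $d_0$ such that $q_{j+d_0}>4Kq_j$ for all $j$. By \eqref{eq:cf}, the points $l\alpha$ with $|l|\le2Kq_j$ are $1/(2q_{j+d_0})$-separated modulo $1$. By the Cauchy--Schwarz inequality, the terms with $k=0$ and $l\neq0$ contribute
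\[
\ll\frac1{q_{j+d}}\Big(\sum_{0<|l|\le2Kq_j}\|l\alpha\|^{-2}\Big)^{1/2}\ll\frac{q_{j+d_0}}{q_{j+d}}.
\]
By \eqref{eq:cf}, both errors tend to $0$ as $d\to\infty$, uniformly in $j$ and $p$.
\end{proof}

\subsection{Occupation times}
\begin{definition}\label{def:occ}
Let $0<c\le1$. We say that $\Xi\in\cA$ has \textbf{occupation exponent} $c$ if, for every $\varepsilon>0$,
\begin{equation}\label{eq:occ}
\#\{0\le m<n:\ |\Xi_m(p)-a|\le R\}\ll_\varepsilon n^{1+\varepsilon}\Big(\frac{R^2}n\Big)^c
\end{equation}
uniformly in $n\ge1$, $R\ge1$, $p\in\T^2$ and $a\in\R$.
\end{definition}

Since $\Xi_{m_0+m}(p)=\Xi_{m_0}(p)+\Xi_m(T^{m_0}p)$, the bound \eqref{eq:occ} then holds for any $n$ consecutive values of $m$.

\begin{proposition}\label{prop:occ}
For every non-zero $\Xi^0\in\cA$ there is $c>0$ such that all functions in some neighbourhood of $\Xi^0$ in $\cA$ have occupation exponent $c$.
\end{proposition}
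\begin{proof}
Let $\mu=\|\Xi^0\|_2$. Choose a trigonometric polynomial $\Xi^1\in\cA$ with
\[
C_0\|\Xi^1-\Xi^0\|_\cA\le\mu/100,\qquad \|\Xi^1\|_2\ge9\mu/10.
\]
We consider all $\Xi\in\cA$ with $C_0\|\Xi-\Xi^0\|_\cA\le\mu/100$. Let
\[
S=\{m\ge0:|\Xi_m(p)-a|\le R\}.
\]

\emph{Step 1: $S$ has gaps at every large scale.} Apply Lemma \ref{lem:QV} to $\Xi^1$ and Lemma \ref{lem:weyl} to $\Xi-\Xi^1$. Among any $q_{j+d}$ consecutive integers we find $m$ with
\[
|\Xi_{m+q_j}(p)-\Xi_m(p)|\ge\tfrac\mu2\sqrt{q_j}.
\]
At one of the times $m$ and $m+q_j$, the path is therefore at distance at least $\frac\mu4\sqrt{q_j}$ from $a$. This remains true if we increase $d$. We take $d$ so large that $C_0\|\Xi\|_\cA\sqrt{q_{j-d}}\le\frac\mu8\sqrt{q_j}$ for all $j\ge d$ and all $\Xi$ in our neighbourhood. By Lemma \ref{lem:weyl}, the path then stays at distance at least $\frac\mu8\sqrt{q_j}$ from $a$ for $q_{j-d}$ steps.

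Let $j_0$ be the least integer with $j_0\ge d+2$ and $\mu\sqrt{q_{j_0}}>8R$. We have shown that, for $j\ge j_0$, any $3q_{j+d}$ consecutive non-negative integers contain $q_{j-d}$ consecutive integers outside $S$.

\emph{Step 2: each gap lowers the density.} For a power of two $w$, let $\mathfrak d(w)$ be the largest density of $S$ in a dyadic interval $[bw,(b+1)w)$, $b\in\Z_{\ge0}$. It is non-increasing in $w$. Choose powers of two
\[
w_j^-\in\big(q_{j-d}/4,\ q_{j-d}/2\big],\qquad w_j^+\in\big[3q_{j+d},\ 6q_{j+d}\big).
\]
By Step 1, for $j\geq j_0$, every dyadic interval of length $w_j^+$ contains a dyadic interval of length $w_j^-$ that misses $S$. Hence
\begin{equation}\label{eq:step}
\mathfrak d(w_j^+)\le\Big(1-\frac{w_j^-}{w_j^+}\Big)\mathfrak d(w_j^-)\le\exp\Big(-\frac{q_{j-d}}{24\,q_{j+d}}\Big)\mathfrak d(w_j^-).
\end{equation}
Put $d_1=2d+10$ and $j_v=j_0+vd_1$. By \eqref{eq:cf} we have $w^+_{j_v}\le w^-_{j_{v+1}}$, so the inequalities \eqref{eq:step} for $j=j_0,j_1,\ldots$ can be chained.

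\emph{Step 3: counting the scales.} We may assume that $n$ is large and $R^2\le n^{1-\varepsilon}$, since otherwise \eqref{eq:occ} is trivial. We have $q_{j_0-1}\ll R^2$, so $q_{j_0}\le n$ by \eqref{eq:roth}. Let $V$ be the largest integer with $q_{j_V}\le n$. Then $j_{V+1}\ll\log n$, and \eqref{eq:D} gives
\[
\log(n/R^2)\le\log\big(q_{j_{V+1}}/q_{j_0-1}\big)+O(1)\le\Lambda d_1V+o(\log n).
\]
Thus $V\ge\log(n/R^2)/(2\Lambda d_1)\gg_\varepsilon\log n$. Using \eqref{eq:D} again,
\[
\frac1V\sum_{0\le v<V}\log\frac{q_{j_v+d}}{q_{j_v-d}}\le\frac1V\log\frac{q_{j_V-d}}{q_{j_0-d}}\le\Lambda d_1+1.
\]
By Jensen's inequality, $\sum_{v<V}q_{j_v-d}/q_{j_v+d}\ge Ve^{-\Lambda d_1-1}$. Since $w^+_{j_{V-1}}\le n$, we conclude from \eqref{eq:step} that
\[
\#\big(S\cap[0,n)\big)\le2n\,\mathfrak d(w^+_{j_{V-1}})\le2n\Big(\frac{R^2}n\Big)^c,\qquad c=\frac{e^{-\Lambda d_1-1}}{48\Lambda d_1}.\qedhere
\]
\end{proof}

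\subsection{Admissible roofs}
We will need a derivative of $\Psi$ whose order is large compared with the reciprocal of its occupation exponent.

\begin{definition}\label{def:adm}
A smooth roof $\Phi$ with normal form $\Psi$ is \textbf{admissible} if there are an integer $r\ge1$, a real polynomial $Q$ and a number $c_*\in[1/r,1]$ with the following property. All functions in some neighbourhood of $Q(\partial_y)\partial_y^r\Psi$ in $\cA$ have occupation exponent $c_*$.
\end{definition}

The zero function has no occupation exponent, so an admissible roof has $\Psi\ne0$.

\begin{proposition}\label{prop:adm}
Every real-analytic roof with $\Psi\ne0$ is admissible. The admissible roofs form an open and dense subset of the positive functions in $C^\infty(\T^2)$.
\end{proposition}
\begin{proof}
Let $\Phi$ be real-analytic with $\Psi\ne0$. Choose $k_0\ge1$ such that the part $\Xi^0$ of $\Psi$ with frequencies $|k|=k_0$ is non-zero. Proposition \ref{prop:occ} gives an exponent $c_*$ that is valid on an open neighbourhood of $\Xi^0$. Choose an even $r\ge1/c_*$. For $k\neq0$ put
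\[
w_k=|2\pi k|^r|k|^{1/2}\sum_l|\widehat\Psi(l,k)|,\qquad h(k)=(2\pi ik)^{-r}\,\mathbf 1_{|k|=k_0},
\]
and put $w_0=h(0)=0$. Both sequences are real and even, and $w_k$ decays exponentially. If $P$ is an even real polynomial, then $Q(z)=P(z/2\pi i)$ is a real polynomial, and
\[
\|Q(\partial_y)\partial_y^r\Psi-\Xi^0\|_\cA=\sum_k|P(k)-h(k)|\,w_k.
\]
By Lemma \ref{lem:poly} in the appendix, this can be made arbitrarily small. Hence $\Phi$ is admissible.

For fixed $r$ and $Q$, the map $\Phi\mapsto Q(\partial_y)\partial_y^r\Psi$ is continuous from $C^\infty(\T^2)$ to $\cA$. This gives openness. For density, approximate $\Phi$ by a trigonometric polynomial. If its normal form vanishes, add a small multiple of $\cos2\pi y$.
\end{proof}

\section{Strategy of Proof of the Main Theorem}
By Proposition \ref{prop:adm}, it remains to show that the special flow under an admissible roof has countable Lebesgue spectrum. From now on $\Phi$ is admissible. We rescale time so that $\int\Phi=1$, which does not affect admissibility.

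Fix a large integer $N$. We use the coordinates $(u,y)$ with $u=Nx$, and we set
\[
F_n=N^{-1/2}\Psi_n,\qquad Z_\nu=\partial_u-\frac\nu N\partial_y.
\]
By \eqref{eq:corr}, $\Delta^N_{f,g}(\lambda)$ is a sum over $n\asymp N$ of oscillatory integrals with phase $\lambda\sqrt NF_n$. We describe the gradient of $F_n$ by the \textbf{enhanced path}
\[
(B_n,I_n)=(\partial_yF_n,\ Z_nF_n).
\]
The first component $B_n=N^{-1/2}(\partial_y\Psi)_n$ is a rescaled theta sum. Since $\partial_x(f\circ T^m)=(\partial_xf+m\partial_yf)\circ T^m$, the second component is
\[
I_n=-N^{-3/2}\sum_{0\le m<m'\le n}(\partial_y\Psi)\circ T^m+N^{-3/2}(\partial_x\Psi)_n.
\]
The last term is of lower order, and the sum over the triangle is the iterated integral $-\int_0^{n/N}B\de t$. As functions of $t=n/N$, and up to factors $N^\varepsilon$, the path $B$ is $\frac12$-H\"older and the path $I$ is Lipschitz.

The proof has two steps.
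\begin{enumerate}
\item In Section \ref{sec:trans} we show that the set $\cE_N$ of points whose enhanced path comes near the origin at \emph{some} time $n\asymp N$ has measure $O(N^{-\delta})$.
\item In Section \ref{sec:ac} we remove $\cE_N$ from the test function. What is left has no stationary point at any time $n\asymp N$. By \eqref{eq:L1}, the removal changes $\Delta^N_{f,g}$ by $O(\Leb(\cE_N)^{1/2})$ in $L^1$. This is summable over dyadic $N$, however small $\delta$ is.
\end{enumerate}

Step (1) is a deterministic analogue of the fact that a Brownian motion and its integral do not return to zero simultaneously \cite{McK}. Its proof plays a rough path against a smoother one, as in the rough path version of Norris's lemma \cite{HP}, and combines this with a quantitative Sard argument in the spirit of \cite{Yo}. Step (2) is related to the method of \cite{FP,DF} for proving the existence of densities. The separation of points with good and bad shear, and the use of functions with thin support to bound the multiplicity from below, appear in \cite{FFK} in a setting with square-integrable correlations.

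\section{Transience of the Enhanced Path}\label{sec:trans}
In this section $D$ denotes a derivative $\partial_u^a\partial_y^b$, of order $|D|=a+b$. We write $A\lessapprox A'$ if $|A|\ll_\varepsilon N^\varepsilon A'$ for every $\varepsilon>0$. The constants may depend on $\Phi$ and on the derivatives involved, but not on the point or on the times. The measure $\Leb$ on $\T^2$ has total mass $1$. Let
\[
\cE_N=\big\{p\in\T^2:\ \max(|B_n(p)|,|I_n(p)|)\le N^{-1/20}\text{ for some }n\in[N/2,5N]\big\}.
\]

\begin{theorem}\label{thm:trans}
There is $\delta>0$ such that $\Leb(\cE_N)\ll N^{-\delta}$.
\end{theorem}

We first prove regularity estimates. We then treat separately the returns at which $I_n$ vanishes to low order in $(u,y)$ and those at which it is flat.

\subsection{H\"older estimates}
\begin{lemma}\label{lem:holder}
For integers $n,n',\nu\in[0,6N]$, every $D$ and every $b\ge0$,
\begin{equation}\label{eq:holder}
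DZ_\nu^b(F_n-F_{n'})\lessapprox\Big(\frac{|n-n'|}N\Big)^{1/2}\Big(\frac{\max(|n-\nu|,|n'-\nu|)}N\Big)^b.
\end{equation}
In particular,
\begin{equation}\label{eq:reg}
DF_n\lessapprox1,\qquad B_n-B_{n'}\lessapprox\Big(\frac{|n-n'|}N\Big)^{1/2},\qquad DI_n-DI_{n'}\lessapprox\frac{|n-n'|}N.
\end{equation}
\end{lemma}
\begin{proof}
Let $n'<n$. Since $\partial_u=Z_\nu+\frac\nu N\partial_y$, we may assume that $D=\partial_y^a$. By \eqref{eq:char},
\[
\partial_y^aZ_\nu^b(e_{l,k}\circ T^m)=(2\pi ik)^{a+b}\Big(\frac{m+l/k-\nu}N\Big)^b\,e_{l,k}\circ T^m.
\]
For $(l,k)\in\mathcal I$ and $n'\le m<n$ we have $m+l/k\in[n',n)$. The weight $((m+l/k-\nu)/N)^b$ is monotone on each side of its zero. So its supremum and its total variation are at most twice the last factor in \eqref{eq:holder}. By Lemma \ref{lem:weyl} and \eqref{eq:roth}, the sum of $e_{l,k}\circ T^m$ over any subinterval of $[n',n)$ is $\lessapprox\sqrt{|k|(n-n')}$. Summation by parts and the rapid decay of $\widehat\Psi$ give \eqref{eq:holder}.

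The first two bounds in \eqref{eq:reg} are special cases, since $F_0=0$. The third follows from
\[
I_n-I_{n'}=Z_n(F_n-F_{n'})-\frac{n-n'}N\,\partial_yF_{n'}.\qedhere
\]
\end{proof}

\subsection{Returns of finite order}
The function $\partial_y\Psi$ is a non-zero element of $\cA$. By Proposition \ref{prop:occ} it has an occupation exponent $c\in(0,1]$. The next lemma rests on two observations. A simple zero of $DI_n$ moves with controlled speed as $n$ varies. Along the resulting curve, $B_n$ is small only for a small proportion of times.

\begin{lemma}\label{lem:finite}
Fix $0<\delta'\le1/20$, and let $\eta=N^{-\delta'}$ and $\kappa=\eta^{c/10}$. Fix $D$ and $\partial\in\{\partial_u,\partial_y\}$, and put $G_n=DI_n$. The set of $p$ for which some $n\in[N/2,5N]$ satisfies
\begin{equation}\label{eq:three}
|B_n(p)|\le\eta,\qquad|G_n(p)|\le\eta,\qquad|\partial G_n(p)|\ge\kappa
\end{equation}
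has measure $\lessapprox\kappa$.
\end{lemma}
\begin{proof}
Let $L=N^\varepsilon$, with $\varepsilon$ small and $N$ large. By \eqref{eq:reg}, for all times in $[0,6N]$,
\begin{gather*}
|\partial^2G_n|+|\partial B_n|\le L,\qquad |B_n-B_{n'}|\le L\big(|n-n'|/N\big)^{1/2},\\
|G_n-G_{n'}|+|\partial G_n-\partial G_{n'}|\le L|n-n'|/N.
\end{gather*}
Let $v\in\{u,y\}$ be the coordinate in which $\partial$ differentiates, and freeze the other coordinate. Divide the $v$-circle into arcs of length between $\kappa/(8L)$ and $\kappa/(4L)$. By Fubini's theorem, it suffices to show that our set meets each arc $\mathcal V$ in length $\lessapprox\kappa^2$.

Cover the integers in $[N/2,5N]$ by $O(\eta^{-1/2})$ \emph{blocks}. Each block consists of $\lceil\eta^{-1/2}\rceil$ consecutive \emph{sub-blocks} of $\lceil\eta N\rceil$ consecutive integers. Fix a block $\mathcal J$, so that $\#\mathcal J\asymp\eta^{1/2}N$. Let $\mathcal P$ be the set of $(v,n)\in\mathcal V\times\mathcal J$ that satisfy \eqref{eq:three}, and suppose that $(v_0,n_0)\in\mathcal P$. Since $L\eta^{1/2}=o(\kappa)$, we have
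\begin{equation}\label{eq:mono}
|\partial G_n(v)|\ge\kappa/2\qquad\text{on }\mathcal V\times\mathcal J.
\end{equation}

We first count the sub-blocks that contain the time of a point of $\mathcal P$. If $(v,n)\in\mathcal P$, then $|G_{n_0}(v)-G_{n_0}(v_0)|\ll L\eta^{1/2}$. By \eqref{eq:mono}, $|v-v_0|\ll L\eta^{1/2}/\kappa$. It follows that
\[
|B_{n'}(v_0)|\ll L^2\eta^{1/2}/\kappa\qquad\text{for every $n'$ in the sub-block of }n.
\]
This is a condition on the single orbit through $v_0$. We apply \eqref{eq:occ} to $\partial_y\Psi$ on $\mathcal J$, with $R\asymp L^2\sqrt{\eta N}/\kappa$. The proportion of $n'\in\mathcal J$ that satisfy the condition is
\[
\ll L\big(L^4\eta^{1/2}\kappa^{-2}\big)^c\le L^5\kappa^3,
\]
because $\eta^{c/2}=\kappa^5$. Hence $O(L^5\kappa^3\eta^{-1/2})$ sub-blocks occur.

Fix one of them and a time $n_1$ in it. Every $(v,n)\in\mathcal P$ with $n$ in this sub-block satisfies $|G_{n_1}(v)|\ll L\eta$. By \eqref{eq:mono}, these $v$ lie in an interval of length $O(L\eta/\kappa)$. Thus the projection of $\mathcal P$ to $\mathcal V$ has length $O(L^6\kappa^2\eta^{1/2})$. Summing over the blocks gives $O(L^6\kappa^2)$, as required.
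\end{proof}

\subsection{Flat returns}
Let $r,Q,c_*$ be as in Definition \ref{def:adm}, and put
\[
\Xi=Q(\partial_y)\partial_y^r\Psi,\qquad M=\deg Q+r-1.
\]
At a flat return, an $r$-fold iterated integral of $\Xi$ is small. This integral depends very weakly on the final time, but it is rough as a function of the initial time. We therefore vary the initial time.

\begin{lemma}\label{lem:flat}
Fix $0<\delta'\le1/20$ and let $\eta=N^{-\delta'}$. Let $\cF$ be the set of $p$ for which some $n\in[N/2,5N]$ satisfies $|DI_n(p)|\le\eta$ for all $|D|\le M$. Then $\Leb(\cF)\lessapprox\eta^{c_*/3}$.
\end{lemma}
\begin{proof}
Choose a set $\mathcal G$ of $O(\eta^{-1/r})$ integers in $[N/2,6N]$ such that every integer in this interval is within $\eta^{1/r}N$ of $\mathcal G$. Fix $p\in\T^2$. We count the integers $s$ with $0\le s<\eta^{2/3}N$ and $T^sp\in\cF$.

Given such an $s$, let $n$ be a corresponding time and put $\nu=n+s$. Choose $\nu_0\in\mathcal G$ with $|\nu-\nu_0|\le\eta^{1/r}N$. We have
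\[
F_n\circ T^s=F_\nu-F_s,\qquad(Z_nf)\circ T^s=Z_\nu(f\circ T^s),\qquad(\partial_yf)\circ T^s=\partial_y(f\circ T^s).
\]
The definition of $\cF$ therefore gives
\begin{equation}\label{eq:flat}
|\partial_y^aZ_\nu^b(F_\nu-F_s)(p)|\ll\eta\qquad\text{for }b\ge1,\ a+b\le M+1.
\end{equation}

Let $\mathcal D=Q(\partial_y)Z_{\nu_0}^r$. We make three estimates at the point $p$.

First, expand $Z_{\nu_0}^r=(Z_\nu+\frac{\nu-\nu_0}N\partial_y)^r$. The terms containing $Z_\nu$ are covered by \eqref{eq:flat}. The remaining term has the factor $((\nu-\nu_0)/N)^r$, of modulus at most $\eta$. With \eqref{eq:reg} this gives
\[
\mathcal D(F_\nu-F_s)\lessapprox\eta.
\]

Second, \eqref{eq:holder} gives
\[
\mathcal D(F_{\nu_0}-F_\nu)\lessapprox\big(|\nu-\nu_0|/N\big)^{r+1/2}\le\eta.
\]

Third, expand $Z_{\nu_0}^r=(Z_0-\frac{\nu_0}N\partial_y)^r$. By \eqref{eq:holder}, each term of $\mathcal DF_s$ containing $Z_0$ is $\lessapprox(s/N)^{3/2}\le\eta$. Hence
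\[
\mathcal DF_s-\Big(-\frac{\nu_0}N\Big)^rN^{-1/2}\,\Xi_s\lessapprox\eta.
\]

Since $\nu_0\ge N/2$, the three estimates combine to
\[
\Xi_s(p)-a\lessapprox\eta\sqrt N,\qquad a=\sqrt N\Big(-\frac N{\nu_0}\Big)^r\mathcal DF_{\nu_0}(p).
\]
The level $a$ depends on $p$ and $\nu_0$, but not on $s$. By \eqref{eq:occ}, for each $\nu_0$ the proportion of $s\in[0,\eta^{2/3}N)$ satisfying this condition is $\lessapprox(\eta^2/\eta^{2/3})^{c_*}=\eta^{4c_*/3}$. We sum over $\nu_0\in\mathcal G$ and use $1/r\le c_*$. The proportion of $s$ with $T^sp\in\cF$ is then
\[
\lessapprox\eta^{4c_*/3-1/r}\le\eta^{c_*/3},
\]
uniformly in $p$. Integrating over $p$ proves the lemma, because $T$ preserves $\Leb$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Put $\eta_0=N^{-1/20}$ and $\eta_{j+1}=\eta_j^{c/10}$, so that $\eta_0\le\eta_1\le\cdots\le\eta_M$. Let $p\in\cE_N$, with corresponding time $n$.

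Suppose that $|DI_n(p)|\le\eta_{|D|}$ for all $|D|\le M$. Then $p$ lies in the set of Lemma \ref{lem:flat} with $\eta=\eta_M$.

Otherwise, consider a derivative of least order for which this inequality fails. Its order is positive, so we can write it as $\partial D$ with $|D|=j<M$. Then \eqref{eq:three} holds with $G_n=DI_n$, $\eta=\eta_j$ and $\kappa=\eta_{j+1}$.

There are finitely many choices of $\partial$ and $D$. Lemmas \ref{lem:finite} and \ref{lem:flat} give $\Leb(\cE_N)\lessapprox\eta_M+\eta_M^{c_*/3}$, and $\eta_M$ is a fixed negative power of $N$.
\end{proof}

\section{Absolute Continuity and Multiplicity}\label{sec:ac}
We now estimate the functions $\Delta^N_{f,g}$ of Section \ref{sec:spectral}. For the multiplicity argument we need to let $f$ and $g$ depend on $N$.

\begin{lemma}\label{lem:phase}
Let $\cK\subset\R\smallsetminus\{0\}$ be compact, and fix constants $C_{a,b}$. Let $N$ be large, and let $f,g\in C^\infty(\T^2)$ satisfy
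\begin{equation}\label{eq:symbol}
|\partial_x^a\partial_y^bf|+|\partial_x^a\partial_y^bg|\le C_{a,b}\,N^{1+11a/10}\qquad(a,b\ge0).
\end{equation}
Then, uniformly in $N$, $f$ and $g$,
\[
\|\Delta^N_{f,g}\|_{L^1(\cK)}\ll\|f\|_2\,\|g\mathbf 1_{\cE_N}\|_2+N^{-1}.
\]
\end{lemma}
\begin{proof}
Gradients and distances are taken in the coordinates $(u,y)$. Let $\cE'$ be the set where $|\nabla F_n|\le N^{-1/15}$ for some $n\in[N/2,5N]$. For such $n$ we have $\max(|B_n|,|I_n|)\le6|\nabla F_n|$. By \eqref{eq:reg}, the $3N^{-1/10}$-neighbourhood of $\cE'$ is contained in $\cE_N$ when $N$ is large. By mollifying an indicator function, we obtain a smooth $\theta:\T^2\to[0,1]$ with
\[
\theta=0\text{ near }\cE',\qquad\theta=1\text{ outside }\cE_N,\qquad|D\theta|\ll N^{|D|/10}.
\]
The function $\theta$ does not depend on $n$. We can therefore apply \eqref{eq:L1}, which gives
\[
\|\Delta^N_{f,(1-\theta)g}\|_{L^1(\R)}\ll\|f\|_2\|g\mathbf 1_{\cE_N}\|_2.
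\]

For the other part, \eqref{eq:corr} and \eqref{eq:normal} give
\begin{equation}\label{eq:osc}
\Delta^N_{f,\theta g}(\lambda)=\frac1{2\pi}\sum_n\int_{\T^2}e^{-i\lambda\sqrt NF_n}A_n\de p,
\end{equation}
where
\[
A_n=e^{-i\lambda(n+\gamma\circ T^n-\gamma)}\,(f\circ T^n)\,\theta\,\overline g\int e^{-i\lambda z}\rho(z)\,\omega\Big(\frac{\Phi_n+z}N\Big)\de z.
\]
By \eqref{eq:Phin}, $A_n=0$ unless $n\in[N/2,5N]$. For these $n$, we use the identity $\partial_u(f\circ T^n)=(\partial_uf+\frac nN\partial_yf)\circ T^n$, the same identity for $\gamma$, and the bounds \eqref{eq:symbol} and \eqref{eq:reg}. They give
\[
|DA_n|\ll N^{2+|D|/10}\qquad(\lambda\in\cK).
\]
On the support of $\theta$ we have $|\nabla F_n|>N^{-1/15}$. By \eqref{eq:reg}, the vector field $Y_n=\nabla F_n/|\nabla F_n|^2$ satisfies $|DY_n|\ll N^{1/15+|D|/10}$ there. An integration by parts replaces $A_n$ by $(i\lambda\sqrt N)^{-1}\operatorname{div}(A_nY_n)$. This improves the bounds on the amplitude and on all its derivatives by the factor
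\[
N^{-1/2+1/15+1/10}=N^{-1/3}.
\]
After twelve integrations by parts, each integral in \eqref{eq:osc} is $O(N^{-2})$. Their sum is $O(N^{-1})$, uniformly on $\cK$.
\end{proof}

\begin{proposition}\label{prop:ac}
The special flow under an admissible roof has absolutely continuous spectrum on the functions of mean zero.
\end{proposition}
\begin{proof}
Fix $f\in C^\infty(\T^2)$ and a compact set $\cK\subset\R\smallsetminus\{0\}$. By \eqref{eq:tele}, Lemma \ref{lem:phase} and Theorem \ref{thm:trans},
\[
\|\mathsf s^{2N}_{f,f}-\mathsf s^N_{f,f}\|_{L^1(\cK)}\ll N^{-\delta/2}+N^{-1}.
\]
Thus $\mathsf s^N_{f,f}$ converges in $L^1_{\mathrm{loc}}(\R\smallsetminus\{0\})$ along the powers of two. By Lemma \ref{lem:LP}, the limit is a density for $\sigma_{f,f}$ on $\R\smallsetminus\{0\}$.

As $f$ and $\chi$ vary, the functions $f(p)\chi(z)$ span a dense subspace of $L^2(\T^2\times(0,\min\Phi))$. Finitely many images of this slab under the flow cover the whole space. By fact (a) in Section \ref{sec:spectral}, all spectral measures are absolutely continuous away from $0$. By ergodicity, those of mean zero functions have no atom at $0$.
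\end{proof}

\begin{proposition}\label{prop:mult}
The special flow under an admissible roof has countable Lebesgue spectrum.
\end{proposition}
\begin{proof}
Fix $J\ge1$ and a compact set $\cK\subset\R\smallsetminus\{0\}$. By Proposition \ref{prop:ac} and fact (b), it suffices to prove that $\dim\mathcal H_\lambda\ge J$ for almost every $\lambda\in\cK$.

Let $N_0$ be a large power of two and put $w=N_0^{-11/10}$. Fix $\varphi\in C_c^\infty(-1,1)$ with $\|\varphi\|_2=1$. For $x_0\in\T$ define
\[
f_a(x,y)=w^{-1/2}\varphi\Big(\frac{x-x_0}w\Big)\e(ay),\qquad1\le a\le J,
\]
extended periodically in $x$. These functions are orthonormal and have the same modulus. They satisfy \eqref{eq:symbol} for every $N\ge N_0$, with constants independent of $N_0$ and $x_0$.

By \eqref{eq:Phin}, only the terms with $|n|\le5N_0$ contribute to \eqref{eq:corr} when $|t|\le2N_0$. By \eqref{eq:roth}, we have $\|n\alpha\|>2w$ for $0<|n|\le5N_0$, and then $(f_a\circ T^n)\overline{f_b}=0$. So only $n=0$ contributes, and
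\[
\mathsf s^{N_0}_{f_a,f_b}(\lambda)=\mathbf 1_{a=b}\,\mathsf r(\lambda),\qquad\mathsf r(\lambda)=\frac1{2\pi}\Big|\int e^{-i\lambda z}\chi(z)\de z\Big|^2.
\]
The function $\mathsf r$ is real-analytic and not identically zero, hence positive almost everywhere.

Let $\mathsf s_{ab}$ be the density of $\sigma_{f_a,f_b}$ on $\R\smallsetminus\{0\}$. We sum \eqref{eq:tele} over the powers of two $N\ge N_0$ and apply Lemma \ref{lem:phase}. This gives
\begin{equation}\label{eq:gram}
\max_{a,b}\|\mathsf s_{ab}-\mathbf 1_{a=b}\,\mathsf r\|_{L^1(\cK)}\ll\sum_{N=2^j\ge N_0}\big(\|f_1\mathbf 1_{\cE_N}\|_2+N^{-1}\big).
\end{equation}
The average of $\|f_1\mathbf 1_{\cE_N}\|_2^2$ over $x_0\in\T$ equals $\Leb(\cE_N)$. By the Cauchy--Schwarz inequality and Theorem \ref{thm:trans}, we can choose $x_0$ so that the right side of \eqref{eq:gram} is $O(N_0^{-\delta/2}+N_0^{-1})$.

As $N_0\to\infty$, the matrices $(\mathsf s_{ab})$ therefore converge in measure on $\cK$ to $\mathsf r$ times the identity. So they are invertible outside a subset of $\cK$ whose measure tends to $0$. By fact (b), they are singular almost everywhere on the set $\{\lambda\in\cK:\dim\mathcal H_\lambda<J\}$. This set does not depend on $N_0$, so it is null.
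\end{proof}

\begin{proof}[Proof of the Main Theorem \ref{thm:main}]
Let $\mathcal O$ be the set of smooth positive $\tau$ whose roof \eqref{eq:roof} is admissible. By Proposition \ref{prop:mult}, $\phi^\tau$ has countable Lebesgue spectrum for every $\tau\in\mathcal O$. The linear map $\tau\mapsto\Phi$ is continuous and has a continuous right inverse. Hence $\mathcal O$ is open and dense, by Proposition \ref{prop:adm}. If $\tau$ is real-analytic and not trivial, then $\Phi$ is real-analytic and $\Psi\ne0$. So $\tau\in\mathcal O$, again by Proposition \ref{prop:adm}. This proves (i) and (ii).
\end{proof}

\section{Closing Remarks}
The dichotomy in Theorem \ref{thm:main}(i) can be decided from the Fourier coefficients of the roof, through Lemma \ref{lem:normal}. For example, the roof $2+\cos2\pi y$ has normal form $\cos2\pi y$. The special flow under this roof has countable Lebesgue spectrum for almost every $\alpha$, and for every quadratic irrational $\alpha$.

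\begin{remark}\label{rem:smooth}
Analyticity is used only in Proposition \ref{prop:adm}, and admissibility only in Lemma \ref{lem:flat}. For an arbitrary smooth $\Psi\ne0$, Proposition \ref{prop:occ} gives an occupation exponent $c_r>0$ for each $\partial_y^r\Psi$. We have not shown that $c_r\ge1/r$ for some $r$. Such a bound would extend Theorem \ref{thm:main}(i) to all smooth time-changes.
\end{remark}

\begin{remark}
The proof gives spectral densities in $L^1$. It does not show that the correlations of smooth functions are square-integrable, and we make no claim about their optimal rate of decay.
\end{remark}

\appendix
\section{Polynomial Approximation with Exponential Weights}
We include the proof of the classical fact used in Proposition \ref{prop:adm}.

\begin{lemma}\label{lem:poly}
Let $(w_k)_{k\in\Z}$ be non-negative and even, with $\sum_kw_ke^{a|k|}<\infty$ for some $a>0$. Let $h:\Z\to\R$ be even and bounded. For every $\varepsilon>0$ there is an even real polynomial $P$ with $\sum_k|P(k)-h(k)|w_k<\varepsilon$.
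\end{lemma}
\begin{proof}
Let $(b_k)$ be a bounded real sequence with $\sum_kb_kk^jw_k=0$ for all $j\ge0$. The function $\sum_kb_kw_ke^{ikz}$ is holomorphic for $|\Im z|<a$, and all its derivatives vanish at $0$. It is therefore zero, so $b_kw_k=0$ for all $k$. By the Hahn--Banach theorem, real polynomials are dense in the real space $\ell^1(w)$. Replacing a polynomial by its even part does not increase its distance from $h$.
\end{proof}

\end{document}
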